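\documentclass[12pt]{article}
\usepackage{amssymb, latexsym, amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{pro}{Proposition}
\newtheorem{rem}{Remark}
\newenvironment{proof}{\noindent {\em Proof. }}{\hfill $\Box$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\Dil}{\operatorname{Dil}}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\TF}{\operatorname{TF}}
\newcommand{\no}{\noindent}
\title{Small $k$-dilation and null-homotopy:\\ the optimal range of $k$ up to a constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a map from a closed $m$-manifold to $S^n$, $m>n$, is
null-homotopic if its $k$-dilation is sufficiently small and
$k\le n/(4(m-n)+2)$. This carries the homotopy criterion for area
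decreasing maps over to $k$-dimensional volumes. Together with examples of
Guth, it shows that the largest $k$ for which such a criterion holds is
comparable to $m/(m-n)$, with absolute constants. An integral bound on
$\wedge^kdf$ is also sufficient.
\end{abstract}

\section{Introduction}

The $k$-dilation of a $C^1$ map between Riemannian manifolds is
$\Dil_k(f)=\sup|\wedge^kdf|$, the largest factor by which $f$ stretches
$k$-dimensional volume. Gromov showed that a map $S^m\to S^n$, $m\ge2$, of
small $2$-dilation is null-homotopic. He asked for which $k$, $m$, $n$ and
which norms the smallness of $\wedge^kdf$ has this effect
\cite[p.~231]{Gr}. For $k=2$ the mean curvature flow gives a precise answer.
Tsui and Wang \cite{TW} used it to deform every area decreasing map between
unit spheres to a constant. K.-W.~Lee and Y.-I.~Lee \cite{LL} extended this
to variable curvature, and further extensions are in \cite{SS,TTW,LTW}.

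For $k\ge3$ the answer depends on the dimensions. Guth \cite{Gu1} found, for
each $n\ge2$ and infinitely many $m$, essential maps $S^m\to S^n$ of
arbitrarily small $3$-dilation. In \cite{Gu2} he showed that for $m>n$ and
$k>(m+1)/2$ every class in $\pi_m(S^n)$ has representatives of arbitrarily
small $k$-dilation. He also showed that this fails for $k\le(m+1)/2$ if the
class is detected by a Steenrod square. Such classes exist only for
$m-n=1,3,7$. The question for the remaining torsion classes is described as
open in \cite{Ch}.

Our main results apply to all homotopy classes and all closed domains.

\medskip
\no{\bf Theorem \ref{thm1} }{\it Let $M$ be a closed Riemannian manifold of
dimension $m=n+d$, where $d\ge1$, and suppose that
\[1\le k\le\frac{n}{4d+2}.\]
Then there is $\varepsilon=\varepsilon(M,n)>0$ such that every $C^1$ map
$f:M\to S^n$ with $\Dil_k(f)<\varepsilon$ is homotopic to a constant map.}

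\medskip
\no{\bf Theorem \ref{thm2} }{\it In Theorem \ref{thm1} the hypothesis
$\Dil_k(f)<\varepsilon$ can be replaced by
$\|\wedge^kdf\|_{L^\gamma}<\varepsilon$, where $\gamma=(4d+2)n/k$.}

\medskip
The linear dependence on $d$ is the main point, and it cannot be improved.
When $d\equiv1\pmod 8$, the examples of \cite{Gu1} show that the conclusion
fails on $M=S^m$ for $k>2m/(d+2)$. So for the $k$-dilation, Gromov's question
has the following answer up to an absolute constant.

\medskip
\no{\bf Corollary \ref{cor1} }{\it For $m>n\ge2$, let $\kappa(m,n)$ be the
largest $k$ such that, on every closed Riemannian $m$-manifold, all maps to
$S^n$ of sufficiently small $k$-dilation are null-homotopic. Then
\[\frac1{13}\cdot\frac m{m-n}<\kappa(m,n)<6\cdot\frac m{m-n}.\]}

\no{\bf Corollary \ref{cor2} }{\it Let $d\ge1$ and let
$a\in\pi_{n_0+d}(S^{n_0})$ be stably non-trivial. For $n\ge n_0$, let
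$k_n(a)$ be the least $k$ for which $\Sigma^{n-n_0}a$ has representatives of
arbitrarily small $k$-dilation. Then
\[\frac n{4d+2}<k_n(a)\le1+\frac{n_0(n+d)}{n_0+d}.\]}

The upper bounds in both corollaries come from Guth's construction, and the
lower bounds are what we add. We do not claim that the constant $4$ is sharp,
and we do not estimate $\varepsilon$. For $k=2$, and for classes detected by
a Steenrod square, the results quoted above are stronger on spheres.

The proof does not use a flow. We cut the target by random coordinate
hyperplanes and apply $f$ to several nearby points at once. Suppose that the
points lie in a cell of size $s$ and that each is constrained by at least $k$
hyperplanes. Then the chance that they meet $\mu$ different hyperplanes in a
way visible to homology is $O(\varepsilon s^\mu)$. There are about $s^{-m}$
cells, so for a suitable choice of hyperplanes this never happens with
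$\mu>m$, at any scale. This is only homological information. But it can be
recorded with a separate copy of the Eilenberg--MacLane spectrum $H\Z$ for
each group of points. We show that these copies assemble into enough of the
Adams resolution of the sphere to detect every stable class of stem at most
$d$.

Several ingredients have earlier sources. Guth \cite{Gu2} estimated volumes
of chains under $f\times f$, and the random choice of hyperplanes goes back
to Federer and Fleming \cite{F}. Diagrams of Cartesian powers and diagonals
are used to study mapping spaces in \cite{Ar,Po}. Proposition \ref{adams} is
a variant of the cubical description of the Adams tower. Proposition
\ref{graph} uses deletion and contraction as in \cite{HR}. Proposition
\ref{key} was suggested by the vanishing of $\Gamma$-homology for \'etale
algebras \cite{RW}.

The homotopy theory, which does not involve $f$, is in \S2. We prove Theorem
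\ref{thm1} in \S3, Theorem \ref{thm2} in \S4, and the corollaries in \S5.

\section{Preliminaries}

Throughout, $m=n+d$, $q=4d+2$ and $n\ge qk$. We write
$[q]=\{1,\dots,q\}$.

We work in the $\infty$-category of spectra \cite{Lu}. The sphere spectrum is
$\Sp$, a pointed space stands for its suspension spectrum, and $\lim$ means
homotopy limit over a finite poset. A spectrum is \emph{$a$-truncated} if
$\pi_i=0$ for $i>a$. A spectrum or a diagram is \emph{built from} a list of
others if it is obtained from them by finitely many extensions. We use the
following standard facts (see \cite[Ch.~XI]{BK}).
\begin{itemize}
\item[(L1)] Limits and extensions of $a$-truncated spectra are $a$-truncated.
A limit over a poset whose nerve has dimension $h$ lowers connectivity by at
most $h$.
\item[(L2)] If $g:\mathcal A\to\mathcal B$ is a map of posets and
$\{a:g(a)\le b\}$ is contractible for every $b$, then restriction along $g$
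preserves limits.
\item[(L3)] A diagram that vanishes outside a downward closed subposet has
the same limit as its restriction to that subposet.
\end{itemize}
Let $\Tw\mathcal A$ be the poset of pairs $a\le a'$ in $\mathcal A$, with
$(a,a')\le(b,b')$ if $b\le a\le a'\le b'$. Its nerve is a subdivision of that
of $\mathcal A$, so (L2) applies to $(a,a')\mapsto a'$.

\subsection*{The coefficients}

Since $H\Z$ is a commutative ring spectrum, the smash power $H\Z^{\wedge A}$
is a covariant functor of the finite set $A$. So is its Postnikov truncation
\[R(A)=\tau_{\le2d}\,H\Z^{\wedge A}.\]
Recall that the cofiber $H\Z/\Sp$ of the unit has $\pi_i=0$ for $i<2$. Let
$\cU$ be the poset of subsets of $[q]$ with at least $q-d=3d+2$ elements, and
put $R_\infty=\lim_{V\in\cU}R(V)$.

\begin{pro}\label{adams}
The cofiber of the unit $\Sp\to R_\infty$ has $\pi_i=0$ for $i\le d+1$.
\end{pro}
\begin{proof}
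The nerve of $\cU$ is contractible and has dimension $d$. The cofiber of
$H\Z^{\wedge V}\to R(V)$ begins in degree at least $2d+2$, so by (L1) we may
ignore the truncation.

The cofiber of $\Sp\to H\Z^{\wedge V}$ is built from one diagram for each
non-empty $A\subset[q]$. This diagram equals $(H\Z/\Sp)^{\wedge A}$ if
$A\subset V$ and zero otherwise. If $|A|>d$, its limit begins in degree at
least $2(d+1)-d$. If $|A|\le d$, then $V\mapsto A\setminus V$ is a homotopy
equivalence from $\{V\in\cU:A\not\subset V\}$ to the contractible poset of
non-empty subsets of $A$. The limit is then zero, by (L3) applied to the
quotient of the constant diagram.
\end{proof}

Let $\Gamma$ be a graph with vertex set $V$, possibly with loops and multiple
edges. For a set $A$ of edges, let $V/A$ be the set of components of the
graph $(V,A)$. Denote by $\TF(\Gamma)$ the total fiber of the cube
$A\mapsto R(V/A)$.

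\begin{pro}\label{graph}
If $\Gamma$ consists of a connected graph on $v$ vertices together with some
isolated vertices, then $\TF(\Gamma)$ is $(3d+1-v)$-truncated.
\end{pro}
\begin{proof}
Suppose first that the connected part is a tree. If $v\le d+1$, the claim
holds because $R$ is $2d$-truncated. We show that $\TF(\Gamma)=0$ if the tree
has more than $d$ edges.

Choose a vertex as base point, and regard $\pi_eR$, $e\le2d$, as a functor
from pointed finite sets to abelian groups. In the category of such functors,
the tensor powers $\widetilde\Z[\,\cdot\,]^{\otimes i}$ of the reduced free
abelian group are projective generators, and they corepresent the cross
effects \cite{Pi}. The $i$-th cross effect of $\pi_eR$ is
$\pi_e(H\Z\wedge(H\Z/\Sp)^{\wedge i})$, which is zero for $i>d$. Hence
$\pi_eR$ has a resolution by sums of tensor powers with $i\le d$.

The vectors $u-u'$, for the edges $uu'$ of the tree, are part of a basis of
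$\widetilde\Z[V]$, and contracting an edge kills its vector. So the cube
$\widetilde\Z[V/A]^{\otimes i}$ is a sum of cubes indexed by monomials of
length $i$ in this basis. If $i\le d$, each monomial omits some edge, and its
cube is constant in that direction. Thus the cubes $\pi_eR(V/A)$ have acyclic
total complexes, and $\TF(\Gamma)=0$.

In general we use induction on the number of edges and the fiber sequence
\[\TF(\Gamma)\to\TF(\Gamma-e)\to\TF(\Gamma/e).\]
If there is a loop $e$, the second map is an equivalence. Otherwise take $e$
on a cycle. The middle term is $(3d+1-v)$-truncated and the last is
$(3d+2-v)$-truncated, which gives the claim.
\end{proof}

We identify a partition with its set of parts, and write $J\le I$ if $J$
refines $I$. For $U\subset V$ in $\cU$, let $\Pi(U,V)$ be the poset of
partitions of $V$ all of whose parts meet $U$. For a non-constant function
$\chi$ on $V$, let $\Pi_\chi(U,V)$ be the subposet of partitions having a
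part on which $\chi$ is not constant.

\begin{pro}\label{part}
If $\Omega$ is $\Pi(U,V)$ or $\Pi_\chi(U,V)$, then the cofiber of
$R(V)\to\lim_{I\in\Omega}R(I)$ is $0$-truncated.
\end{pro}
\begin{proof}
For $i\in V\setminus U$, let $\Gamma_i$ be the set of edges joining $i$ to
the points of $U$. In the second case add one more set $\Gamma_0$, consisting
of the edges $uu'$ with $\chi(u)\ne\chi(u')$. A partition belongs to $\Omega$
exactly when every $\Gamma_i$ has an edge inside one of its parts.

Consider the poset of families $(A_i)$ with
$\emptyset\ne A_i\subset\Gamma_i$, and its map $(A_i)\mapsto V/\bigcup A_i$
to $\Omega$. The families whose image refines a given $I\in\Omega$ have a
greatest element. So by (L2) we may compute the limit over the families.

For a single cube, the cofiber of the map from the initial vertex to the
limit over the other vertices is the suspension of the total fiber. Applying
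this to each $i$, we see that our cofiber is built from the spectra
\[\Sigma^{|K|}\TF\Big(\bigsqcup_{i\in K}\Gamma_i\Big),\qquad
K\text{ a non-empty set of indices.}\]
Apart from isolated vertices this graph is connected, and its connected part
has at least $|U|+|K|-1\ge3d+1+|K|$ vertices. Now apply Proposition
\ref{graph}.
\end{proof}

\subsection*{A diagram of configurations}

Let $\cP$ be the set of quadruples $p=(U,V,J,I)$ with $U\subset V$ in $\cU$
and $J\le I$ in $\Pi(U,V)$. We write $J_p$ and so on when needed. Put
$p\le p'$ if
\[U'\subset U\subset V\subset V'\quad\text{and}\quad
J'|_V\le J\le I\le I'|_V .\]
All parts of $J'$ and $I'$ meet $V$, so there are surjections
$J'\to J\to I\to I'$, compatible with composition. We call the parts of $J$
\emph{slots} and the parts of $I$ \emph{clusters}. As $p$ increases, slots
split and clusters merge.

The fiber of $\cP\to\Tw\cU$ over $(U,V)$ is $\Tw\Pi(U,V)$. If
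$(U,V)\le(U',V')$, the elements of this fiber below $p'$ have a greatest
element, namely $(U,V,J'|_V,I'|_V)$. By (L2),
\begin{equation}\label{iter}
\lim_{\cP}\ \simeq\ \lim_{(U,V)\in\Tw\cU}\ \ \lim_{\Tw\Pi(U,V)} .
\end{equation}
Since $\Pi(U,V)$ is contractible, it follows that
$\lim_{p}R(V_p)\simeq R_\infty$.

Let $P=[-m-\frac12,m+\frac12]$, divided into $2m+1$ unit intervals. Let $Y$
be the polyhedral $n$-sphere obtained from the cubical complex $P^n$ by
attaching a cone to its boundary. From now on an \emph{edge} is a pair
$e=(l,i)$ with $l\in[n]$ and $i\in\Z$, $|i|\le m$. It stands for the interval
$(i-\frac12,i+\frac12)$ in the $l$-th coordinate. For
$y=(y_j)\in(P^n)^J$, put
\[E(y)=\{(l,i):\ |y_{j,l}-i|<\tfrac12\text{ for some }j\},\qquad
E_0=\{(l,0):l\in[n]\}.\]
An edge used by several slots is counted only once.

Divide $[n]$ into blocks $B_1,\dots,B_q$ of size at least $k$, and put
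$B_A=\bigcup_{u\in A}B_u$. We say that the slot $j$ \emph{owns} the
coordinates in $B_j$. For $p\in\cP$ and $0\le r\le m$, define
\begin{align*}
O_p&=\{y\in(\operatorname{int}P^n)^J:\ |y_{j,l}|<\tfrac12
\text{ whenever $j$ owns $l$}\},\\
T_p&=Y^J\setminus O_p,\\
L^r_p&=T_p\cup\{y\in(P^n)^J:\ |E(y)|\le r\},\\
Z^r_p&=\text{one-point compactification of }
\{y\in O_p:\ E_0\subset E(y),\ |E(y)|\le r\}.
\end{align*}
Then $T_p\subset L^r_p$ are subcomplexes of $Y^J$, and $Z^r_p$ is a quotient
complex of $L^r_p/T_p$. For $p\le p'$, the diagonal $Y^J\to Y^{J'}$ preserves
$E(y)$ and maps $T_p$ into $T_{p'}$. So $T$, $L^r$ and $Z^r$ are diagrams on
$\cP$.

For $r\ge n$, let $S^n_r$ be the sphere obtained from $Y$ by collapsing the
complement of the open central cube. For $r<n$, let it be a point. The
diagonal $S^n_r\to Z^r_p$ and the surjection $V\to I$ give maps
\begin{equation}\label{comp}
R_\infty\wedge S^n_r\longrightarrow
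G^r:=\lim_{p\in\cP}R(I_p)\wedge Z^r_p ,
\end{equation}
compatible as $r$ increases.

\begin{pro}\label{key}
For $0\le r\le m$, the fiber $F^r$ of (\ref{comp}) has $\pi_rF^r=0$.
\end{pro}
\begin{proof}
Both sides vanish if $r<n$, so let $r\ge n$. Fix $U\subset V$ and write
$\Pi=\Pi(U,V)$. The spaces $O_p$ and $Z^r_p$ then depend only on $J$. By
(\ref{iter}) and (L1), it suffices to show that the composite
\begin{equation}\label{fib}
R(V)\wedge S^n\to\lim_{\Tw\Pi}R(I)\wedge S^n\to
\lim_{\Tw\Pi}R(I)\wedge Z^r(J)
\end{equation}
has $r$-truncated cofiber. The cofiber of the first map is $n$-truncated, by
Proposition \ref{part}.

For a function $\chi$ on $V$, let $\mathbf 1_\chi(J)$ be $S^0$ if $\chi$ is
constant on each part of $J$, and a point otherwise. We claim that the
cofiber of $S^n\to Z^r(J)$, as a diagram, is built from diagrams
$\Sigma^i\mathbf 1_\chi$ with $i\le r$ and $\chi$ non-constant.

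Filter $Z^r(J)$ by $|E(y)|$. The quotients are wedges of the
compactifications $Z_E(J)$ of $\{y\in O(J):E(y)=E\}$, where $E\supset E_0$
and $|E|\le r$. For the one-part partition $\{V\}$, the space $Z_E(\{V\})$ is
$S^n$ if $E=E_0$ and a point otherwise. So it is enough to prove the claim
for the cofiber of each diagonal $Z_E(\{V\})\to Z_E(J)$.

Put $E_V=\{(l,0):l\in B_V\}$. Every $y\in O(J)$ has $E(y)\supset E_V$. For
$E_V\subset E'\subset E$, let $W_{E'}(J)$ be the compactification of
$\{y\in O(J):E(y)\subset E'\}$. Then $Z_E(J)$ is the total cofiber of the
cube $E'\mapsto W_{E'}(J)$, which has dimension $|E|-|E_V|$.

Fix $E'$. In the $l$-th copy of $P$, take all the vertices together with the
edges in $E'$. Let $A_l$ be the set of components of this union that miss
$\partial P$. Since $|E'|\le m$, no component contains both the central edge
and an end point of $P$. In particular, for $l\in B_V$ the central edge lies
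in a component $c_l\in A_l$.

The space $W_{E'}(J)$ is a smash product over the pairs $(j,l)$. The factor
is $S^1$ if $j$ owns $l$. Otherwise it is equivalent to $(A_l)_+$, by
collapsing each component. Recording the owned coordinates, and the component
in which each coordinate lies, therefore gives an equivalence
\[W_{E'}(J)\simeq S^{|E_V|}\wedge\bigvee_\chi\mathbf 1_\chi(J).\]
Here $\chi$ runs over the functions $V\to\prod_lA_l$ with $\chi(u)_l=c_l$ for
$l\in B_u$. This equivalence commutes with the diagonals, and the constant
functions $\chi$ make up $W_{E'}(\{V\})$. The claim follows.

Finally, let $\chi$ be non-constant. By (L2) and (L3),
$\lim_{\Tw\Pi}R(I)\wedge\mathbf 1_\chi(J)$ is the fiber of
$\lim_\Pi R\to\lim_{\Pi_\chi}R$. This is also the fiber of the map between
the two cofibers in Proposition \ref{part}, so it is $0$-truncated. Hence the
second map in (\ref{fib}) has $r$-truncated cofiber.
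\end{proof}

\section{Proof of Theorem 1}

\begin{thm}\label{thm1}
Let $M$ be a closed Riemannian manifold of dimension $m=n+d$, where $d\ge1$,
and suppose that $1\le k\le n/(4d+2)$. Then there is
$\varepsilon=\varepsilon(M,n)>0$ such that every $C^1$ map $f:M\to S^n$ with
$\Dil_k(f)<\varepsilon$ is homotopic to a constant map.
\end{thm}

We will construct a null-homotopy of $f$ in the filtered spectrum
$G^\bullet$, and then apply Propositions \ref{key} and \ref{adams}. Fix a
smooth triangulation $X$ of $M$, with skeleta $X^{(r)}$, and identify $S^n$
with $\R^n\cup\{\infty\}$. We assume $\varepsilon\le1$. Constants $C$ depend
only on $M$, $X$ and $n$.

\subsection*{Step 1. Nearby points and their labels}

Let $X_i$ be the $i$-th dyadic edgewise subdivision of $X$. It cuts an
$r$-simplex into $2^{ir}$ simplices of diameter at most $C2^{-i}$. The cells
$\tau\times\{2^{-i}\}$ and $\tau\times[2^{-i-1},2^{-i}]$, for $\tau$ in $X_i$
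and $i\ge0$, decompose $X\times(0,1]$. Take the barycentric subdivision, with
its usual ordering of vertices.

For a closed simplex $Q$ of this subdivision, choose a power $s=s(Q)$ of
$\frac12$ with $Q\subset X\times[s,2s]$. Let $r(Q)$ be the least $r$ such
that $Q$ lies over $X^{(r)}$. Then
\begin{equation}\label{count}
\operatorname{diam}Q\le Cs(Q),\qquad
\#\{Q:\ s(Q)=s,\ r(Q)=r\}\le Cs^{-r}.
\end{equation}

A \emph{label} is a pair $(p_0,j_0)$ with $p_0\in\cP$ and $j_0\in J_{p_0}$.
Fix $p\in\cP$. A function $c:J\to\{p_0:p_0\le p\}$ gives each slot $j$ the
label consisting of $c(j)$ and the image of $j$ in $J_{c(j)}$. We call $c$ a
\emph{marking} if $c(j')=c(j)$ whenever $j'$ and $j$ have the same image in
$J_{c(j)}$. Markings are ordered pointwise, and the constant function $p$ is
the greatest one. They have the following property.
\begin{itemize}
\item[(M)] If $c\le c'$ and $j$ has $c'$-label $(p_0,j_0)$, then every slot
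with image $j_0$ in $J_{p_0}$ has the same $c$-label as $j$.
\end{itemize}
Indeed $c(j)\le p_0$, so such a slot has the same image as $j$ in $J_{c(j)}$.

Define a finite simplicial set $D_p(Q)$ as follows. A $t$-simplex consists of
markings $c_0\le\dots\le c_t$ and a possibly degenerate $t$-simplex $\xi_j$
of $Q$ for each slot $j$. We require $\xi_j=\xi_{j'}$ if $j$ and $j'$ have
the same $c_0$-label. By (M), this condition passes to faces. The simplicial
set $D_p(Q)$ is a homotopy colimit of powers of $Q$ over the poset of
markings, so it is contractible.

Slots in different clusters have different images in every $J_{p_0}$ with
$p_0\le p$. Hence
\[D_p(Q)=\prod_{b\in I}D_b(Q),\]
where $D_b(Q)$ is defined in the same way using only the set $J_b$ of slots
in the cluster $b$. (A cluster is always understood to come with its $p$.)
For $p\le p'$, composition with $J'\to J$ embeds $D_p(Q)$ in $D_{p'}(Q)$.
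This embedding preserves labels, and it is the product over $b'\in I'$ of
maps $\prod_{b\mapsto b'}D_b(Q)\to D_{b'}(Q)$.

\subsection*{Step 2. The random maps}

Choose the following parameters independently and uniformly.
\begin{itemize}
\item For each edge $e=(l,i)$, a number $w_e\in[i-\frac18,i+\frac18]$.
\item For each label $\ell=(p_0,j_0)$ and each $l\notin B_{j_0}$, a number
$\omega_l(\ell)\in[0,\frac18]$.
\end{itemize}
For $l\in B_{j_0}$ put $\omega_l(\ell)=0$. This defines a vector
$\omega(\ell)\in\R^n$.

Let $0<\delta<\frac18$. Let $\psi_l:P\to P$ be the continuous monotone map
that sends $[w_e-\delta,w_e+\delta]$ linearly onto $[i-\frac12,i+\frac12]$
for each $e=(l,i)$, and is locally constant elsewhere. Extend
$\psi_1\times\dots\times\psi_n$ to a Lipschitz map $\psi:S^n\to Y$ of degree
one, sending the complement of $P^n$ into the cone and the complement of
$2P^n$ to its apex.

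On a simplex $\sigma=(c_0\le\dots\le c_t;(\xi_j))$ of $D_p(Q)$ use
barycentric coordinates $\lambda$. Let $(x_j,z_j)\in X\times(0,1]$ be the
point of $\xi_j$ with coordinates $\lambda$. Let $z_{j,i}$ be the height of
the $i$-th vertex of $\xi_j$, and let $\ell_{j,i}$ be the $c_i$-label of $j$.
Put
\begin{equation}\label{phi}
o_j=\sum_{i=0}^t\lambda_i\,z_{j,i}\,\omega(\ell_{j,i}),\qquad
\varphi_p(\lambda)=\big(\psi(f(x_j)+o_j)\big)_{j\in J}.
\end{equation}
This defines Lipschitz maps $\varphi_p:|D_p(Q)|\to Y^J$, natural in $p$ and
$Q$. Each is a product of maps $\varphi_b:|D_b(Q)|\to Y^{J_b}$. We write
$\varphi_\#\sigma$ for the push-forward of $\sigma$ as an integral current.

The next estimate is the only place where the dilation is used.

\begin{pro}\label{prob}
Let $\sigma$ be a simplex of $D_p(Q)$, and put $s=s(Q)$. Let $\Delta$ be an
open cube of the complex $(P^n)^J$ which lies in $O_p$ and uses
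$\mu=|E(\Delta)|$ edges. Outside an event of probability at most
$C\varepsilon s^\mu$, the current $\varphi_\#\sigma$ has no mass in $\Delta$
for all sufficiently small $\delta$.
\end{pro}
\begin{proof}
Let $t=\dim\sigma$. Call $(j,l)$ a \emph{constraint} if the corresponding
factor of $\Delta$ is an edge $e(j,l)$ rather than a vertex, and put
\[g_{j,l}=f_l(x_j)+o_{j,l}-w_{e(j,l)}.\]
Let $\sigma_0\subset\sigma$ be the compact set where all the $f(x_j)$ lie in
$2P^n$. The set $\varphi_p^{-1}(\Delta)$ is contained in $\sigma_0$, and on
it all $|g_{j,l}|<\delta$. Almost everywhere on this set, $d\varphi_p$ has
the same rank as the family $(dg_{j,l})$.

Call a class of slots with the same $c_0$-label an \emph{atom}. The slots of
an atom $a$ share a point $(x_a,z_a)$. By (M), different atoms use disjoint
sets of labels along $\sigma$.

If two constraints with the same atom and the same coordinate have different
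edges, then $\varphi_p^{-1}(\Delta)$ is empty. Assume this does not occur.
For each pair $(a,l)$ that has a constraint, choose one \emph{leading}
constraint. If a slot $j$ of $a$ owns $l$, choose $(j,l)$, which is a
constraint because $\Delta\subset O_p$. Let $\nu$ be the number of leading
constraints.

Every other $g_{j',l}$ differs from a leading one by $o_{j',l}-o_{j,l}$, an
affine function of $\lambda$. Let $h$ be the rank of the differentials of
these differences, and let $\sigma'\subset\sigma$ be their common zero set.
If $\nu<t-h$, then $d\varphi_p$ has rank less than $t$ almost everywhere on
$\varphi_p^{-1}(\Delta)$, and there is no mass in $\Delta$. If the leading
constraints have no common zero in $\sigma'\cap\sigma_0$, then by compactness
$\varphi_p^{-1}(\Delta)$ is empty for small $\delta$. So we must bound the
probability that $\nu\ge t-h$ and that such a zero exists. In this event
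$\sigma'$ is a convex polytope of dimension at most $\nu$.

We attach one parameter to each leading constraint. For each
$e\in E(\Delta)$ select one leading constraint with edge $e$, taking that of
the owner of $l$ if $e=(l,0)$ and $l\in B_V$. Its parameter is $w_e$.

Now consider any other leading constraint, belonging to $(a,l)$. No slot of
$a$ owns $l$. It follows that $l\notin B_{j_0}$ for every label $(p_0,j_0)$
used by $a$. For otherwise the owner of $l$ would have image $j_0$, and would
lie in $a$ by (M). We may therefore add a common number $\theta_{a,l}$ to
$\omega_l(\ell)$ for all the labels $\ell$ used by $a$. This number is the
parameter of the constraint. It changes $o_{j,l}$ by $z_a\theta_{a,l}$ for
every $j\in a$ and changes nothing else, so it does not affect $h$ or
$\sigma'$.

Write $\zeta\in\R^\nu$ for these parameters. By Fubini's theorem it suffices
to bound the measure of the set of bad $\zeta$, with the complementary
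parameters fixed. The leading constraints have the form
\[g(\lambda,\zeta)=g(\lambda,0)+A(\lambda)\zeta .\]
The matrix $A$ is triangular. It has $\mu$ diagonal entries equal to $-1$,
and the others are heights $z_a\ge s$. So $|\det A|\ge s^{\nu-\mu}$. The
equation $g=0$ determines $\zeta$ as a function of $\lambda$, with
$d\zeta=-A^{-1}d_\lambda g$. The bad set is null if $\dim\sigma'<\nu$.
Otherwise the area formula bounds its measure by
\begin{equation}\label{area}
s^{\mu-\nu}\int_{\sigma'\cap\sigma_0}\ \sup
\Big|\bigwedge_{\text{leading}}d_\lambda g_{j,l}\Big| ,
\end{equation}
where the supremum is over the allowed values of the parameters.

We have $|dx_a|\le Cs$ and $|do_j|\le Cs$. In each atom $a$ pick a slot $j$
and an element $u\in j\cap U$. For every $p_0\le p$, the image of $j$ in
$J_{p_0}$ contains $u$, since $U\subset V_{p_0}$. Therefore $o_{j,l}=0$ for
all $l\in B_u$, and there are at least $k$ such leading constraints $(j,l)$.
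When we expand the wedge product, each term thus contains between $k$ and $n$
factors $d(f_l\circ x_a)$ for each atom $a$. Put $\rho=|\wedge^kdf|$. Since
$|\wedge^idf|\le\rho^{i/k}$ for $i\ge k$, we obtain
\begin{equation}\label{jac}
\Big|\bigwedge_{\text{leading}}d_\lambda g_{j,l}\Big|
\le Cs^\nu\prod_a\big(\rho(x_a)+\rho(x_a)^{n/k}\big).
\end{equation}
As $\rho<\varepsilon\le1$, the quantity (\ref{area}) is at most
$C\varepsilon s^\mu$.
\end{proof}

\subsection*{Step 3. The choice of parameters}

Apply Proposition \ref{prob} to all $(p,Q,\sigma,\Delta)$, with $\sigma$
non-degenerate, such that $\mu>r(Q)$ or $Q\subset X\times\{1\}$. For each $Q$
there are at most $C$ choices of $(p,\sigma,\Delta)$. By (\ref{count}), the
exceptional events have total probability at most
\begin{equation}\label{sum}
C\varepsilon+C\varepsilon\sum_{s=1,\frac12,\frac14,\dots}\ \sum_{r=0}^m
s^{-r}s^{r+1}\le C'\varepsilon .
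\end{equation}
Take $\varepsilon<1/C'$.

Almost surely there is also no point $x\in X^{(r)}$ with $f(x)\in2P^n$ at
which $f_l(x)=w_{(l,i)}$ for $r+1$ different edges $(l,i)$. This is because a
$C^1$ image of an $r$-dimensional set in $\R^{r+1}$ has measure zero. Fix
parameters that have this property for all $r$ and avoid all the exceptional
events.

By compactness there is a power $s_0<1$ of $\frac12$ such that the following
holds for all small $\delta$. From now on $Q$ ranges over the finitely many
simplices of $X\times[s_0,1]$.
\begin{itemize}
\item[(A)] Suppose that $Q$ meets $X\times\{s_0\}$, that the points $x_j$ lie
in the projection of $Q$ to $X$, and that $|o_j|_\infty\le2s_0$. Then
$(\psi(f(x_j)+o_j))_j\in L^{r(Q)}_p$.
\end{itemize}
The complements of $L^r_p$ and $T_p$ are open sets, and they are unions of
cubes $\Delta\subset O_p$. So we can fix $\delta$ so small that (A) holds
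and, for every simplex $\sigma$ of $D_p(Q)$:
\begin{itemize}
\item[(B)] $\varphi_\#\sigma$ is supported in $L^{r(Q)}_p$;
\item[(C)] if $Q\subset X\times\{1\}$, then $\varphi_\#\sigma$ is supported
in $T_p$.
\end{itemize}

\subsection*{Step 4. From currents to a null-homotopy in $G^\bullet$}

For a cluster $b$, define $T_b\subset Y^{J_b}$ in the same way as $T_p$,
using only the slots of $b$. A point lies in $T_p$ exactly when one of its
cluster components lies in the corresponding $T_b$.

Let $K_b(Q)$ be the smallest subcomplex of $Y^{J_b}$ that contains $T_b$ and
the supports of the currents $\varphi_\#\sigma$, for $\sigma$ in $D_b(Q)$. If
$Q$ meets $X\times\{s_0\}$, we require it also to contain the whole image
$\varphi_b(|D_b(Q)|)$. These complexes increase with $Q$.

The support of a Cartesian product of currents is the product of the
supports. Moreover, a product of currents $\varphi_\#\sigma_b$ is the
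push-forward of the shuffle product of the $\sigma_b$, which is a chain in
the product of the $D_b(Q)$. Hence (A), (B) and (C) give
\begin{equation}\label{supp}
\prod_{b\in I}K_b(Q)\subset L^{r(Q)}_p,\qquad
\prod_{b\in I}K_b(Q)\subset T_p\ \text{ if }Q\subset X\times\{1\}.
\end{equation}
The diagonals are embeddings that take each open cell into an open cell. So
for the same reason they map $\prod_{b\mapsto b'}K_b(Q)$ into $K_{b'}(Q)$.

Call a \emph{multiplicative family} a collection of chain complexes $A_b$,
one for each cluster of each $p$, with chain maps
$\bigotimes_{b\mapsto b'}A_b\to A_{b'}$ for $p\le p'$ that are compatible
with composition. The Eilenberg--MacLane functor $H$ from chain complexes to
spectra is lax symmetric monoidal \cite[\S7.1.2]{Lu}. So such a family gives
a diagram of spectra
\[p\longmapsto\bigwedge_{b\in I_p}HA_b ,\]
where the smash product is over $\Sp$. Maps of families give maps of
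diagrams, and quasi-isomorphisms give equivalences. If the $A_b$ are the
reduced chains on a multiplicative family of pointed spaces $N_b$, this
diagram is $H\Z^{\wedge I}\wedge\bigwedge_bN_b$.

Let $\mathbf I_*$ denote integral currents. By the above, the chain maps
\[\varphi_\#:\ C_*(D_b(Q))\longrightarrow
\mathbf I_*(K_b(Q))/\mathbf I_*(T_b)\]
form a map of multiplicative families, natural in $Q$. On compact polyhedra,
Lipschitz singular chains map quasi-isomorphically both to singular chains
and to integral currents \cite[4.4.1]{F}. Both maps respect products and
push-forwards, so the family on the right is equivalent to the reduced chains
on $K_b(Q)/T_b$. Using the unit of $H\Z^{\wedge I}$ and (\ref{supp}), we
obtain maps of spectra
\begin{equation}\label{theta}
D_p(Q)_+\longrightarrow H\Z^{\wedge I}\wedge\bigwedge_{b\in I}K_b(Q)/T_b
\longrightarrow R(I)\wedge Z^{r(Q)}_p ,
\end{equation}
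natural in $p$ and $Q$.

Every $D_p(Q)$ is contractible. So (\ref{theta}) amounts to maps
$\Sp\to G^{r(Q)}$, natural in $Q$. Taking the homotopy colimit over the
simplices with $r(Q)\le r$ gives a map of filtered spectra
\[\Theta:\ \big(X^{(r)}\times[s_0,1]\big)_+\longrightarrow G^r,
\qquad 0\le r\le m .\]
We identify its two ends.

If $Q\subset X\times\{1\}$, the middle term of (\ref{theta}) is zero, by
(\ref{supp}). So the top end of $\Theta$ is null as a filtered map.

Let $\bar f:X\to S^n$ be $\psi\circ f$ followed by the collapse onto the
central cube. It is the composite of $f$ with a map of degree one. By (A) it
sends $X^{(n-1)}$ to the base point, so it is a filtered map
$X^{(r)}_+\to S^n_r$.

If $Q\subset X\times\{s_0\}$, then $\varphi_b$ maps all of $|D_b(Q)|$ into
$K_b(Q)$. So (\ref{theta}) is the unit of $R(I)$ smashed with the map of
spaces $|D_p(Q)|\to Z^{r(Q)}_p$ given by $\varphi_p$. Pull this map back to
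$Q\times|D_p(Q)|$. Over the point $x\in Q$, move all the $x_j$ linearly to
$x$ and all the $o_j$ linearly to $0$. By (A) this homotopy stays in
$L^{r(Q)}_p$, and it is natural in $p$ and $Q$. It ends at the diagonal image
of $\bar f(x)$. So the bottom end of $\Theta$ is homotopic, as a filtered
map, to
\begin{equation}\label{bottom}
X^{(r)}_+\stackrel{\bar f}{\longrightarrow}S^n_r\longrightarrow
R_\infty\wedge S^n_r\longrightarrow G^r .
\end{equation}
Thus (\ref{bottom}) is null as a filtered map.

\subsection*{Step 5. Conclusion}

By Step 4, the filtered map $X^{(r)}_+\to R_\infty\wedge S^n_r$ lifts to a
filtered map $X^{(r)}_+\to F^r$. We show by induction that this lift is null
for each $r$. If it is null for $r-1$, then $X^{(r)}_+\to F^r$ factors
through a wedge of $r$-spheres, and so it is null by Proposition \ref{key}.

Taking $r=m$, we find that $X_+\to S^n\to R_\infty\wedge S^n$ is null. By
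Proposition \ref{adams}, the fiber of the second map has $\pi_i=0$ for
$i\le n+d=m$. Hence $\bar f$ is stably null-homotopic. Since $n\ge4d+2$, we
have $m\le2n-2$. The Freudenthal suspension theorem now shows that $\bar f$,
and therefore $f$, is homotopic to a constant map.\hfill$\Box$

\begin{rem}
The proof applies without change to any finite simplicial complex of
dimension $m$, and to maps that are $C^1$ on each closed simplex.
\end{rem}

\section{The integral case}

Gromov posed his question for integral norms of $\wedge^kdf$. The estimate
(\ref{jac}) is pointwise, so one further average gives such a version.

\begin{thm}\label{thm2}
Let $M$, $n$, $d$ and $k$ be as in Theorem \ref{thm1}, and put
$\gamma=(4d+2)n/k$. There is $\varepsilon=\varepsilon(M,n)>0$ such that every
$C^1$ map $f:M\to S^n$ with $\|\wedge^kdf\|_{L^\gamma}<\varepsilon$ is
homotopic to a constant map.
\end{thm}
\begin{proof}
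Choose finitely many vector fields that span every tangent space of $M$. Let
$\eta$ be the composite of their flows, for independent times chosen
uniformly in a small interval. Then $\eta$ is a random diffeomorphism,
isotopic to the identity, with $|d\eta|\le C$. For each $x$ the point
$\eta(x)$ depends submersively on the times, so its law has density at most
$C$. Put $\rho=|\wedge^kd(f\circ\eta)|$. Then
\[\mathbb E\,\rho(x)^\gamma\le C\varepsilon^\gamma
\qquad\text{for every }x\in M .\]

Run the proof of Theorem \ref{thm1} for $f\circ\eta$, with $\eta$ as one more
independent random parameter. In (\ref{area}), the polytope $\sigma'$ and the
functions $x_a$ do not depend on $\eta$. There are at most $q$ atoms and
$\gamma=qn/k$. So for $\varepsilon\le1$, H\"older's inequality gives
\[\mathbb E\prod_a\big(\rho(x_a)+\rho(x_a)^{n/k}\big)\le C\varepsilon\]
at each point of $\sigma'$. By (\ref{area}) and (\ref{jac}), Proposition
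\ref{prob} remains true, and so does (\ref{sum}). The rest of the proof is
unchanged. It shows that $f\circ\eta$ is null-homotopic for some $\eta$, and
hence so is $f$.
\end{proof}

\section{Application}

We compare Theorem \ref{thm1} with two known facts.
\begin{itemize}
\item[(G1)] (Guth \cite[Proposition 1]{Gu1}.) Let
$a\in\pi_{n_0+d}(S^{n_0})$ and $n\ge n_0$. If $k>n_0(n+d)/(n_0+d)$, then
$\Sigma^{n-n_0}a$ has representatives of arbitrarily small $k$-dilation.
\item[(G2)] (See the proof of \cite[Theorem 1]{Gu1} and the references
there.) If $d\equiv1\pmod8$, there is a stably non-trivial class in
$\pi_{2+d}(S^2)$. It suspends to the non-zero element in the image of the
$J$-homomorphism.
\end{itemize}

\begin{cor}\label{cor1}
For $m>n\ge2$, let $\kappa(m,n)$ be the largest $k$ such that, on every
closed Riemannian $m$-manifold, all maps to $S^n$ of sufficiently small
$k$-dilation are null-homotopic. Then
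\[\frac1{13}\cdot\frac m{m-n}<\kappa(m,n)<6\cdot\frac m{m-n}.\]
\end{cor}
\begin{proof}
Put $d=m-n$ and $\kappa=\kappa(m,n)$. A map with small Lipschitz constant is
not surjective, so $\kappa\ge1$. By Theorem \ref{thm1},
\[n<(\kappa+1)(4d+2)\le12\kappa d .\]
Hence $m=n+d<13\kappa d$.

Let $d'$ be the largest integer with $d'\le d$ and $d'\equiv1\pmod8$. Then
$d\le d'+7<3(d'+2)$. Suppose that $k>2(n+d')/(d'+2)$. By (G1) and (G2), there
are essential maps $S^{n+d'}\to S^n$ of arbitrarily small $k$-dilation. Their
composites with the projection from $S^{n+d'}\times(S^1)^{d-d'}$ are again
essential and have the same $k$-dilation. So
$\kappa\le2m/(d'+2)<6m/d$.
\end{proof}

The same comparison can be made for a single homotopy class.

\begin{cor}\label{cor2}
Let $d\ge1$ and let $a\in\pi_{n_0+d}(S^{n_0})$ be stably non-trivial. For
$n\ge n_0$, let $k_n(a)$ be the least $k$ for which $\Sigma^{n-n_0}a$ has
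representatives of arbitrarily small $k$-dilation. Then
\[\frac n{4d+2}<k_n(a)\le1+\frac{n_0(n+d)}{n_0+d}.\]
\end{cor}
\begin{proof}
The lower bound is Theorem \ref{thm1} for $M=S^{n+d}$, and the upper bound is
(G1).
\end{proof}

For the classes in (G2), the ratio of these two bounds tends to
$2(4d+2)/(d+2)<8$ as $n\to\infty$. Their thresholds are thus determined
within a factor of $8$, uniformly in the stem.

Finally, consider $k=3$, the first case beyond area. By Theorem \ref{thm1},
maps $S^m\to S^n$ of sufficiently small $3$-dilation are null-homotopic
whenever $n<m\le(13n-6)/12$. By (G1) and (G2), this is false whenever
$m>3n-6$ and $m-n\equiv1\pmod8$. So the least dimension $m$ in which the
criterion fails for $3$-dilation grows linearly with $n$, and so does the
corresponding stem $m-n$.

\begin{thebibliography}{99}
\bibitem{Ar} G. Arone, \emph{A generalization of Snaith-type filtration},
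Trans. Amer. Math. Soc. 351 (1999), 1123--1150.
\bibitem{BK} A. K. Bousfield and D. M. Kan, \emph{Homotopy limits,
completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.
\bibitem{Ch} H. Y. Cheng, \emph{Geometric constructions of mod $p$ cohomology
operations}, arXiv:2510.12574.
\bibitem{F} H. Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem{Gr} M. Gromov, \emph{Carnot--Carath\'eodory spaces seen from
within}, in Sub-Riemannian geometry, Progr. Math. 144, Birkh\"auser, 1996,
79--323.
\bibitem{Gu1} L. Guth, \emph{Homotopically non-trivial maps with small
$k$-dilation}, arXiv:0709.1241.
\bibitem{Gu2} L. Guth, \emph{Contraction of areas vs. topology of mappings},
Geom. Funct. Anal. 23 (2013), 1804--1902.
\bibitem{HR} L. Helme-Guizon and Y. Rong, \emph{A categorification for the
chromatic polynomial}, Algebr. Geom. Topol. 5 (2005), 1365--1388.
\bibitem{LL} K.-W. Lee and Y.-I. Lee, \emph{Mean curvature flow in higher
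co-dimension}, arXiv preprint, 2008. Published as \emph{Mean curvature flow
of the graphs of maps between compact manifolds}, Trans. Amer. Math. Soc. 363
(2011), 5745--5759.
\bibitem{LTW} M.-C. Lee, L.-F. Tam and J. Wan, \emph{Rigidity of area
non-increasing maps}, arXiv:2312.10940.
\bibitem{Lu} J. Lurie, \emph{Higher algebra}, 2017.
\bibitem{Pi} T. Pirashvili, \emph{Dold--Kan type theorem for
$\Gamma$-groups}, Math. Ann. 318 (2000), 277--298.
\bibitem{Po} S. S. Podkorytov, \emph{On homotopy invariants of finite
degree}, arXiv:1209.1952.
\bibitem{RW} A. Robinson and S. Whitehouse, \emph{Operads and
$\Gamma$-homology of commutative rings}, Math. Proc. Cambridge Philos. Soc.
132 (2002), 197--234.
\bibitem{SS} A. Savas-Halilaj and K. Smoczyk, \emph{Homotopy of area
decreasing maps by mean curvature flow}, Adv. Math. 255 (2014), 455--473.
\bibitem{TTW} C.-J. Tsai, M.-P. Tsui and M.-T. Wang, \emph{A new monotone
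quantity in mean curvature flow implying sharp homotopic criteria},
arXiv:2301.09222.
\bibitem{TW} M.-P. Tsui and M.-T. Wang, \emph{Mean curvature flows and
isotopy of maps between spheres}, Comm. Pure Appl. Math. 57 (2004),
1110--1126.
\end{thebibliography}
\end{document}
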